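\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\proof}{\noindent{\sc Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Complete mode-locking in one-parameter families\\ of circle maps with breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the family $F+s$, where $F$ lifts a circle homeomorphism whose derivative has a logarithm of bounded variation. We prove that if the derivative has a discontinuity, then the rotation number is rational for almost every $s$. No condition is placed on the number or on the sizes of the jumps. In particular, every piecewise-affine homeomorphism other than a rotation generates a complete devil's staircase, and almost every such map, with any number of pieces, is Morse--Smale.

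The proof compares the rate at which induction magnifies the parameter with the area covered by the return orbits. It applies to general monotone families. As consequences, almost every direction on a singular dilation torus is Morse--Smale, and internal-wave attractors exist at almost every frequency in every convex polygon except the upright rectangles.
\end{abstract}

%---------------------------------------------------------------
\section{Introduction}

In a monotone family of circle homeomorphisms, the rotation number tends to lock onto rational values over whole intervals of parameters. The locking is \textit{complete} if these intervals have full measure. Whether this happens depends on the singularities of the maps.

For smooth diffeomorphisms the locking is never complete, by the theorems of Arnold and Herman \cite{Arnold,Herman77}. It is complete in the presence of a flat piece \cite{Boyd} or of critical points \cite{Swiatek}. The mildest singularity is a \textit{break}, namely a jump of the derivative. Khanin and Vul proved completeness for piecewise-smooth maps with one break \cite{KhaninVul}, and Khmelev treated several breaks under a non-degeneracy condition \cite{Khmelev}. When the logarithms of the jumps have non-zero sum, the renormalized maps retain a definite non-linearity, which keeps them away from rotations.

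Piecewise-affine homeomorphisms, whose study goes back to Herman \cite[chapter VI]{Herman79}, are the opposite case. Here the sum always vanishes, and the breaks can cancel one another. Cancellation may be exact, when the breaks lie on a common orbit. It may also be asymptotic: Teplinsky constructed a map with breaks on different orbits and an absolutely continuous invariant measure \cite{Teplinsky}. Using Teichm\"uller dynamics, Ghazouani proved that almost every piecewise-affine homeomorphism with \textit{two} breaks is Morse--Smale \cite{Ghazouani}. To our knowledge, the problem has remained open for three or more breaks.

That problem belongs to the genus-one case of a broader conjecture: on a dilation surface which is not a translation surface, almost every direction should be Morse--Smale (see \cite{BFG,Invitation}). For arbitrary dilation surfaces, directions with a closed leaf are known to be dense \cite{BGT}. The same maps govern the rays of internal waves in a polygonal tank \cite{MaasLam,NogueiraTroubetzkoy}, where the Morse--Smale property is the usual hypothesis for the formation of wave attractors \cite{DWZ}. For rectangular trapezoids, the parameters with dense rays are known to have measure zero \cite{LBC}.

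In this paper we settle the problem on the circle. Theorem \ref{thm:main} gives complete locking for every map of Denjoy's class which has a break. Theorem \ref{thm:family} deals with general monotone families. It shows that, apart from a null set of parameters, an irrational rotation number forces the breaks to cancel exactly. Theorem \ref{thm:geometry} proves the conjecture for all dilation tori, and the corresponding statement for all convex polygonal tanks. We make no claim about surfaces of higher genus.

The method has a parallel in the work of Lowenstein and Vivaldi on piecewise isometries of a rhombus \cite{LV}. They freeze the linear part of the map, let the translations depend on a parameter, and induce on the whole family at once. The return map is again such a family, the parameter being magnified by a factor determined by the scaling of the induced domain. The return orbits tile the phase space, and this is checked by adding up their areas.

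Our families are not self-similar, but these two features survive. A return orbit with floors of lengths $\ell_1,\ldots,\ell_k$ magnifies the parameter by a factor comparable to $\sum 1/\ell_i$. Since the floors are disjoint, we have $\sum\ell_i\leqslant1$, so this factor is at least $k^2$. It is much larger than $k^2$ if the floors are very unequal, or if they are all thin. We use the first case to show that a typical irrational parameter has an absolutely continuous invariant measure. We use the second to show that breaks on different orbits seldom come close, so that the measure must be singular unless the breaks cancel.

Some ingredients have well-known precedents. Lower bounds for the growth of the rotation number at irrational values were obtained, for diffeomorphisms, by Tsujii \cite{Tsujii} and Matsumoto \cite{Matsumoto}. The use of the jumps of a return map to rule out absolute continuity is familiar from \cite{DzhalilovKhanin,Liousse}. Our control of close encounters is an analogue of the non-divergence theorem of Kerckhoff, Masur and Smillie \cite{KMS}.

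\subsection{Structure of the paper}

\noindent\textit{Sections 2--4: Setting and statements}\smallskip

We recall Denjoy's theory, introduce towers and admissible families, and state the three theorems.\medskip

\noindent\textit{Section 5: Parameter scaling}\smallskip

The Sliding Lemma measures the magnification of the parameter along a tower. It yields absolute continuity at almost every irrational parameter.\medskip

\noindent\textit{Section 6: Separation of the breaks}\smallskip

The Separation Lemma bounds the measure of the parameters at which two marked orbits nearly meet. It follows that a break is isolated at infinitely many levels of induction.\medskip

\noindent\textit{Sections 7,8: Proofs of the theorems}\smallskip

We combine the two estimates, and then treat dilation tori and polygons.

%---------------------------------------------------------------
\section{Definitions and notation}\label{sec:def}

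We write $\T=\R/\Z$, and $|\cdot|$ for Lebesgue measure. If $f$ is an orientation-preserving homeomorphism of $\T$, then $F$ is a lift of it, and $\rho=\lim F^k(0)/k$ is the rotation number. A point or a short interval of $\R$ and its projection to $\T$ are denoted by the same symbol.

\subsection{Denjoy maps}

We call $f$ a \textit{Denjoy map} if
$$
F(x)=F(0)+\int_0^x e^{\varphi(u)}\,du,
$$
where $\varphi$ is a right-continuous function of bounded variation on $\T$. We denote its variation measure by $|d\varphi|$, and an upper bound for the total mass of this measure by $V$. The right derivative of $F^k$ is $e^{S_k}$, where
$$
S_k=\sum_{l=0}^{k-1}\varphi\circ f^l.
$$
The \textit{jump} at $x$ is $\sigma(x)=\varphi(x)-\varphi(x-0)$, and $x$ is a \textit{break} if $\sigma(x)\neq0$. There are at most countably many breaks, and there are none precisely when $f$ is of class $C^1$. The \textit{total jump} along a non-periodic orbit is the absolutely convergent sum
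$$
J(x)=\sum_{k\in\Z}\sigma(f^k(x)).
$$

A \textit{piecewise-affine} map is understood to have finitely many pieces. It is \textit{Morse--Smale} if it has a finite, non-zero number of periodic orbits, none of which contains a break or has multiplier $1$. Every other orbit then tends to an attracting cycle in the future and to a repelling cycle in the past.

\subsection{Towers}

A \textit{tower} is a pair $(\Delta,k)$, where $\Delta$ is a closed interval of positive length and the arcs $f^l(\Delta)$, $0\leqslant l<k$, have disjoint interiors. Its \textit{area} and its \textit{modulus} are
$$
\mathrm{A}(\Delta,k)=\sum_{l=1}^k|F^l(\Delta)|,
\qquad
\mathrm{M}(\Delta,k)=\sum_{l=1}^k\frac1{|F^l(\Delta)|}.
$$
Disjointness and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\mathrm{A}\leqslant1,\qquad \mathrm{M}\geqslant k^2/\mathrm{A}.
\end{equation}
For $l\leqslant k$, the variation of $S_l$ on the interior of $\Delta$ is at most $V$. Hence
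\begin{equation}\label{eq:distortion}
F^l(v)-F^l(u)\leqslant e^V\,\frac{|F^l(\Delta)|}{|\Delta|}\,(v-u),
\qquad u,v\in\Delta,\quad u\leqslant v.
\end{equation}

\subsection{Irrational rotation number}

Let $\rho$ be irrational, with convergents $p_n/q_n$, and let $\delta_n=|q_n\rho-p_n|$. We use only indices $n\geqslant1$, so that $q_1<q_2<\cdots$. We have \cite{Khinchin}
\begin{equation}\label{eq:cf}
\frac1{2q_{n+1}}<\delta_n<\frac1{q_{n+1}},\qquad 2\delta_{n+2}<\delta_n,\qquad
\mathrm{dist}(l\rho,\Z)\geqslant\delta_n\quad(0<l<q_{n+1}).
\end{equation}
L\'evy's theorem states that, for almost every $\rho$,
\begin{equation}\label{eq:Levy}
\lim_{n\to\infty}\frac{\log q_n}{n}=\frac{\pi^2}{12\log2}=1.186\ldots
\end{equation}

We need Denjoy's theorem and Denjoy's inequality, in the following form \cite[chapter VI]{Herman79}. \textit{If $f$ is a Denjoy map with irrational rotation number, then there is an increasing homeomorphism $G$ of $\R$, commuting with integer translations, such that}
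\begin{equation}\label{eq:Denjoy}
F(G(\theta))=G(\theta+\rho),\qquad\mbox{\textit{and moreover}}\qquad |S_{q_n}|\leqslant V.
\end{equation}
The unique invariant probability measure $\mu$ is the image of $d\theta$ under $G$.

For $x=G(\theta)$ we define
$$
\Delta_n^+(x)=[x,G(\theta+\delta_n)],\qquad
\Delta_n^-(x)=[G(\theta-\delta_n),x],
$$
and we let $U_n(x)$ be the interior of their union. The end-points of $U_n(x)$ are $F^{q_n}(x)-p_n$ and $F^{-q_n}(x)+p_n$. We have $F(\Delta^\pm_n(x))=\Delta_n^\pm(F(x))$ and, on the circle,
\begin{equation}\label{eq:symmetry}
y\in U_n(f^k(x))\iff x\in U_n(f^{-k}(y)).
\end{equation}
By (\ref{eq:cf}), the pair $(\Delta_n^\pm(x),k)$ is a tower whenever $k\leqslant q_{n+1}$.

The interval $\Delta_n^\pm(x)$ contains $\Delta_{n+2}^\pm(x)$, together with an adjacent image of the latter under $f^{q_{n+2}}$ or its inverse. By (\ref{eq:Denjoy}), it follows that $|\Delta_n^\pm(x)|\geqslant(1+e^{-V})|\Delta^\pm_{n+2}(x)|$. Therefore
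\begin{equation}\label{eq:decay}
|\Delta^\pm_{n+D}(x)|\leqslant2\lambda^D\,|\Delta^\pm_n(x)|,
\qquad D\geqslant0,\qquad \lambda=(1+e^{-V})^{-1/2}<1.
\end{equation}

%---------------------------------------------------------------
\section{The model}\label{sec:model}

Let $I$ be a compact interval. A family of Denjoy maps $f_s$, $s\in I$, with lifts $F_s$ and logarithmic derivatives $\varphi_s$, is \textit{admissible} if there are constants $a,K>0$ for which the following hold.
\begin{itemize}
\item[(F1)] $F_s(x)$ is continuous in $(s,x)$.
\item[(F2)] $F_t(x)-F_s(x)\geqslant a(t-s)$ for all $x$ and all $t\geqslant s$.
\item[(F3)] There are a finite Borel measure $\nu$ on $\T$, and $K$-Lipschitz functions $y_1,\ldots,y_d:I\to\R$, with $d\geqslant0$, such that $|d\varphi_s|\leqslant\nu_s$, where
$$
\nu_s(U)=\nu(U)+K\,\#\{i:y_i(s)\in U\}.
$$
\end{itemize}
From now on we set
$$
V=\nu(\T)+Kd,\qquad C_0=e^V/a.
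$$
A \textit{track} is a $K$-Lipschitz function $I\to\R$. Every break of every $f_s$ lies on one of countably many tracks: the $y_i$, and the constant tracks at the atoms of $\nu$.

To avoid boundary effects, we extend the family beyond each end-point $s_*$ of $I$ by $F_s=F_{s_*}+a(s-s_*)$. The rotation number $\rho(s)$ is then a continuous non-decreasing function on $\R$. We let
$$
I^*=\{s\in I:\rho(s)\mbox{ is irrational}\}.
$$
For $s\in I^*$, the symbols $q_n,\delta_n,G,U_n$, etc., refer to the map $f_s$.

The basic example is $F_s=F+s$, where $f$ is any Denjoy map and $\nu=|d\varphi|$. A second example is $F_s(x)=H(H^{-1}(x)+s)$, with $H$ the lift of a piecewise-affine homeomorphism. Here the breaks move with $s$, every total jump is zero, and there is no locking at all.

\subsection{The renormalized parameter}

The meaning of the modulus is clearest when $F_s=F+s$ is piecewise-affine. Take a tower $(\Delta,k)$ for $f_s$ whose floors contain no break, and a point $x$ interior to $\Delta$. For $t$ close to $s$, the chain rule gives
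$$
\frac{F_t^k(x)-F_s^k(x)}{|F_s^k(\Delta)|}=\mathrm{M}(\Delta,k)\,(t-s).
$$
Thus each branch of a return map keeps its slope, and is translated by an affine function of the parameter. In units of the image of the branch, the new parameter is $\mathrm{M}\,(t-s)$. This is the counterpart of the piecewise-affine change of parameter in \cite{LV}. In section \ref{sec:scaling} we prove a one-sided version of this identity, which remains valid when the tower contains breaks.

%---------------------------------------------------------------
\section{Main results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $f$ be a Denjoy map with at least one break. Then the rotation number of $F+s$ is rational for almost every $s\in\R$. If $f$ is piecewise-affine, then the circle map defined by $F+s$ is Morse--Smale for almost every $s$.
\end{theorem}

The piecewise-affine homeomorphisms with $d$ breaks form a manifold of dimension $2d$, fibred by the families $F+s$. By Fubini's theorem, almost every one of them is Morse--Smale, for every $d\geqslant2$.

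Theorem \ref{thm:main} will be deduced from the following statement.

\begin{theorem}\label{thm:family}
Let $(f_s)$ be an admissible family. For almost every $s\in I^*$:

\smallskip
\noindent $i)$ the invariant measure of $f_s$ is absolutely continuous, with a square-integrable density;

\smallskip
\noindent $ii)$ the total jump along every orbit of $f_s$ is zero.
\end{theorem}

The second example of section \ref{sec:model} shows that $I^*$ can have positive measure even though breaks are present.

We now describe two geometrical models. A \textit{dilation torus} is a torus obtained from finitely many plane polygons by gluing pairs of parallel sides through maps $z\mapsto cz+c'$ with $c>0$, the two polygons lying on opposite sides of each seam. The angle at a vertex is a positive multiple of $2\pi$, and Euler's formula forces it to equal $2\pi$. So the oriented lines in a given direction foliate the whole torus. A vertex $v$ is \textit{singular} if the product $c(v)$ of the gluing factors around it differs from $1$. A dilation torus without singular vertices is a translation torus or a Hopf torus, and its foliations are classical.

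Next, let $\Omega$ be a convex polygon, and let $\kappa>0$ be such that no side has slope $\pm\kappa$. We denote by $\gamma^\pm$ the involution of $\partial\Omega$ which exchanges the ends of each chord of slope $\pm\kappa$. The \textit{internal-wave map}, also known as the chess billiard, is $f_\kappa=\gamma^+\circ\gamma^-$. The slope $\kappa$ is determined by the frequency of the waves.

\begin{theorem}\label{thm:geometry}
$i)$ On a dilation torus with a singular vertex, almost every direction has a finite, non-zero number of closed leaves. These leaves avoid the vertices and are hyperbolic, and every other leaf spirals towards one of them at each end.

\smallskip
\noindent $ii)$ Let $\Omega$ be a convex polygon, other than a rectangle with horizontal and vertical sides. For almost every $\kappa$, either $f_\kappa$ is Morse--Smale, or every orbit of $f_\kappa$ converges to a vertex of $\Omega$.
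\end{theorem}

Throughout the next two sections, $(f_s)$ is a fixed admissible family.

%---------------------------------------------------------------
\section{Parameter scaling}\label{sec:scaling}

We begin by showing that a change of parameter of order $1/\mathrm{M}$ pushes an orbit across the whole width of a tower.
\medskip

\noindent{\bf Sliding Lemma.} {\sl Let $(\Delta,k)$ be a tower for $f_s$, with $\Delta=[z,z']$ and modulus $\mathrm{M}$. If $\tau\geqslant C_0/\mathrm{M}$, then
$$
F^k_{s+\tau}(z)\geqslant F_s^k(z'),\qquad F^k_{s-\tau}(z')\leqslant F_s^k(z).
$$}

\proof Let $t=s+\tau$ and $u_l=F_s^{-l}F_t^l(z)$. With $w=F_t^{l-1}(z)$, condition (F2) gives
\begin{equation}\label{eq:step}
F_s^l(u_l)-F_s^l(u_{l-1})=F_t(w)-F_s(w)\geqslant a\tau .
\end{equation}
In particular $z=u_0<u_1<\cdots<u_k$. Suppose that $u_k<z'$. Then all the $u_l$ belong to $\Delta$, and (\ref{eq:distortion}) and (\ref{eq:step}) yield
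$$
u_k-u_0\geqslant\sum_{l=1}^k a\tau e^{-V}\frac{|\Delta|}{|F_s^l(\Delta)|}
=\frac{\tau\mathrm{M}}{C_0}\,|\Delta|\geqslant|\Delta|,
$$
which is a contradiction. So $u_k\geqslant z'$, and this is the first inequality. For the second, start from $z'$ with $t=s-\tau$. The sequence $(u_l)$ now decreases, and its steps obey the same bounds.\qed

We apply the lemma to the towers of the return maps. For $s\in I^*$, put$$
H_n(s)=\int_0^1\frac{\delta_n}{G(\theta+\delta_n)-G(\theta)}\,d\theta .
$$
The denominator has mean value $\delta_n$, so that $H_n(s)\geqslant1$ by the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:tongue}
For every $s\in I^*$ and $n\geqslant1$ there is a parameter $t_n$ such that $\rho(t_n)=p_n/q_n$ and
\begin{equation}\label{eq:tongue}
|t_n-s|\leqslant\frac{C_0}{H_n(s)}\,\Bigl|\rho(s)-\frac{p_n}{q_n}\Bigr|.
\end{equation}
\end{lemma}

\proof Suppose that $\rho(s)<p_n/q_n$. The mean over $\theta$ of the modulus of $(\Delta_n^+(G(\theta)),q_n)$ is $q_nH_n/\delta_n$. Choose $x$ such that the tower over $\Delta_n^+(x)=[x,x']$ has at least this modulus. We have
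$$
F_s^{q_n}(x)<x+p_n=F_s^{q_n}(x').
$$
Let $\tau=C_0\delta_n/(q_nH_n)$, which is the right-hand side of (\ref{eq:tongue}). The Sliding Lemma gives $F^{q_n}_{s+\tau}(x)\geqslant x+p_n$. By continuity, $F_{t_n}^{q_n}(x)=x+p_n$ for some $t_n\in(s,s+\tau]$.

If $\rho(s)>p_n/q_n$, we use $\Delta_n^-(x)$ and the second inequality of the Sliding Lemma.\qed

\begin{proposition}\label{prop:typical}
For almost every $s\in I^*$:

\smallskip
\noindent $i)$ the number $\rho(s)$ satisfies (\ref{eq:Levy});

\smallskip
\noindent $ii)$ $\int_0^1 d\theta/G'(\theta)<\infty$;

\smallskip
\noindent $iii)$ $S_{q_n}\to0$ in $\mu$-measure, as $n\to\infty$.
\end{proposition}

\proof $i)$ Let $Z$ be the set of irrationals whose continued fractions have prescribed partial quotients up to rank $n$. They share the convergent $p_n/q_n$, which is an end-point of the interval $\overline Z$. By lemma \ref{lem:tongue}, each $s\in I^*$ with $\rho(s)\in Z$ lies within $C_0|Z|$ of the interval $\rho^{-1}(p_n/q_n)$, without belonging to it. Hence
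$$
|I^*\cap\rho^{-1}(Z)|\leqslant2C_0|Z|.
$$
A null set of irrationals can be covered by countably many such sets $Z$, of arbitrarily small total measure. So its preimage in $I^*$ is null, and L\'evy's theorem applies.

$ii)$ The monotone function $\rho$ has a finite derivative at almost every $s$. At such a point of $I^*$, inequality (\ref{eq:tongue}) gives $t_n\to s$ and
$$
\limsup_{n\to\infty}H_n(s)\leqslant C_0\,\rho'(s)<\infty .
$$
The integrand in $H_n$ tends to $1/G'(\theta)$ for almost every $\theta$. The claim follows from Fatou's lemma.

$iii)$ By $ii)$, the measurable function $\psi=\log G'$ is finite almost everywhere. Differentiating the conjugacy equation in (\ref{eq:Denjoy}), away from the countably many breaks, we obtain
$$
S_{q_n}(G(\theta))=\psi(\theta+q_n\rho)-\psi(\theta)
$$
for almost every $\theta$. Since $q_n\rho\to0$ modulo $1$, the right-hand side tends to zero in measure, by Lusin's theorem.\qed

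%---------------------------------------------------------------
\section{Separation of the breaks}\label{sec:separation}

We now estimate how often the orbit of one track passes close to another track. The tracks move with $s$, so we first check that a bounded number of iterations outruns this motion.

Fix an integer $r\geqslant KC_0$, and let
$$
I^*_L=\{s\in I^*:q_r<L\},\qquad L=1,2,\ldots
$$
These sets increase to $I^*$.

\begin{lemma}\label{lem:aux} {\rm({\bf Auxiliary Lemma}).}
Let $s\in I^*_L$ and $t=s+\tau$. If $\tau\geqslant0$, then for all $x$
$$
F_t^L(x-K\tau)\geqslant F_s^L(x),\qquad F_t^L(x)\geqslant F_s^L(x)+K\tau .
$$
If $\tau\leqslant0$, then both inequalities are reversed.
\end{lemma}

\proof Let $\tau\geqslant0$; the other case is symmetric. By Denjoy's inequality, the maps $F_s^{q_1},\ldots,F_s^{q_r}$ distort all distances by a factor between $e^{-V}$ and $e^V$.

Put $u_l=F_s^{-l}F_t^l(x-K\tau)$. As in (\ref{eq:step}), the differences $u_l-u_{l-1}$ are non-negative, and they are at least $ae^{-V}\tau$ for $l=q_1,\ldots,q_r$. Thus $u_L\geqslant u_0+r\tau/C_0\geqslant x$, which is the first inequality.

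Now put $v_l=F_s^{L-l}F_t^l(x)$. The differences $v_l-v_{l-1}$ are again non-negative, and they are at least $ae^{-V}\tau$ for $L-l=q_1,\ldots,q_r$. Thus $v_L\geqslant v_0+K\tau$, which is the second inequality.\qed

For $s\in I^*$ and $k\geqslant1$, let $n(k)=n(k,s)$ be the least $n\geqslant1$ such that $q_n\geqslant k$.
\medskip

\noindent{\bf Separation Lemma.} {\sl There is a constant $C_1$, depending only on the family, with the following property. For any tracks $b$ and $y$, and any integers $D\geqslant0$ and $|k|\geqslant4L$, the set
$$
B=\bigl\{s\in I^*_L\,:\,y(s)\in U_{n(|k|)+D}\bigl(f_s^k(b(s))\bigr)\pmod 1\bigr\}
$$
satisfies $|B|\leqslant C_1\lambda^D/|k|$.}
\medskip

\proof By (\ref{eq:symmetry}), changing the sign of $k$ amounts to exchanging the two tracks. So we assume that $k>0$. We write $B=\bigcup_{p\in\Z}B_p$, where $B_p$ is defined by the lifted condition
\begin{equation}\label{eq:Bp}
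y(s)+p\in U_{n(k)+D}\bigl(F_s^k(b(s))\bigr).
\end{equation}
Let $R$ be the maximum of $|F_s(x)-x|$ on $I\times\R$. The interval in (\ref{eq:Bp}) has length less than $1$, and $b-y$ varies by at most $2K|I|$. Hence at most $2Rk+2K|I|+3$ of the sets $B_p$ are non-empty. It therefore suffices to prove that
\begin{equation}\label{eq:diam}
\mathrm{diam}\,B_p\leqslant2\eta,\qquad \eta=8C_0\lambda^D/k^2 .
\end{equation}

Let $s\in B_p$, and let $t=s+\tau\in I$, with $\tau\geqslant\eta$. We divide the orbit of length $k$ into three parts, of lengths $L$, $k'$ and $L$, where $k'=k-2L\geqslant k/2$. Put
$$
n=n(k,s),\qquad z=F_s^L(b(s)),\qquad \Delta=\Delta^+_{n+D}(z)=[z,z'].
$$

\textit{First part.} Since $b(t)\geqslant b(s)-K\tau$, the Auxiliary Lemma gives $F_t^L(b(t))\geqslant z$.

\textit{Second part.} The tower $(\Delta_n^+(z),k')$ has area at most $1$. Applying (\ref{eq:decay}) to each floor, we find that $(\Delta,k')$ has area at most $2\lambda^D$. By (\ref{eq:CS}), its modulus is at least $k^2/(8\lambda^D)=C_0/\eta$. The Sliding Lemma then gives $F_t^{k'}(z)\geqslant F_s^{k'}(z')$.

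\textit{Third part.} Combining these inequalities, and using the Auxiliary Lemma once more, we obtain
$$
F_t^k(b(t))\geqslant F_s^{k'+L}(z')+K\tau .
$$

The point $F_s^{k'+L}(z')$ is the right end-point of the open interval in (\ref{eq:Bp}), so it exceeds $y(s)+p$. As $y(t)\leqslant y(s)+K\tau$, we conclude that
$$
F_t^k(b(t))>y(t)+p\qquad\mbox{for } t\in I,\ t\geqslant s+\eta .
$$
The same argument with $\Delta^-_{n+D}(z)$ shows that
$$
F_t^k(b(t))<y(t)+p\qquad\mbox{for } t\in I,\ t\leqslant s-\eta .
$$
If two points of $B_p$ were at distance $2\eta$ or more, then both inequalities would hold at their mid-point. This proves (\ref{eq:diam}).\qed

Fix a track $b$. For $s\in I^*$ we write $b_k=f_s^k(b(s))$, and we define
\begin{equation}\label{eq:W}
W_{n,m}(s)=\sum_{|k|<q_n}\nu_s\bigl(U_{n+m}(b_k)\setminus\{b_k\}\bigr),\qquad n\geqslant1,\ m\geqslant0.
\end{equation}
This quantity bounds the non-linearity which $f_s^{q_n}$ collects near the orbit of $b(s)$, the orbit itself excluded. The index $m$ specifies how near.

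\begin{proposition}\label{prop:isolated}
Let $b$ be a track. For almost every $s\in I^*$ and every $\varepsilon>0$, there are $m\geqslant0$ and $c>0$ such that
\begin{equation}\label{eq:good}
W_{n,m}(s)\leqslant\varepsilon\qquad\mbox{and}\qquad q_n\delta_{n+m}\geqslant c
\end{equation}
for infinitely many $n$.
\end{proposition}

\proof It suffices to consider $s\in I_L^*$, with $L$ fixed. The terms of (\ref{eq:W}) with $|k|<4L$ tend to zero as $n\to\infty$, because the punctured intervals decrease to the empty set. Let $W'_{n,m}$ be the sum of the other terms.

Let $I^*_{L,N}$ be the set of $s\in I_L^*$ for which $q_N\leqslant e^{2N}$. A given $k$ occurs in $W'_{n,m}$ only if $n\geqslant n(|k|)$. Putting $D=n+m-n(|k|)$, we have, on $I^*_{L,N}$,
$$
\sum_{n=1}^NW'_{n,m}(s)\leqslant
\sum_{4L\leqslant|k|\leqslant e^{2N}}\ \sum_{D\geqslant m}\nu_s\bigl(U_{n(|k|)+D}(b_k)\bigr).
$$
The measure $\nu_s$ is a superposition, of total mass $V$, of point masses moving along tracks. Indeed, $\nu$ is a superposition of masses on constant tracks. By Fubini's theorem and the Separation Lemma,
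$$
\int_{I_L^*}\nu_s\bigl(U_{n(|k|)+D}(b_k)\bigr)\,ds\leqslant\frac{VC_1\lambda^D}{|k|}.
$$
The sum of $1/|k|$ over the above range is at most $4N$. Hence
$$
\int_{I^*_{L,N}}\frac1N\sum_{n=1}^NW'_{n,m}(s)\,ds\leqslant\frac{4VC_1\lambda^m}{1-\lambda}.
$$
By proposition \ref{prop:typical}~$i)$, almost every $s\in I_L^*$ belongs to $I^*_{L,N}$ for all large $N$. Fatou's lemma now shows that the function
$$
w_m(s)=\liminf_{N\to\infty}\frac1N\sum_{n=1}^NW_{n,m}(s)
$$
has integral $O(\lambda^m)$ over $I^*_L$. Consequently $\inf_mw_m(s)=0$ almost everywhere.

Take such an $s$, for which (\ref{eq:Levy}) also holds, and choose $m$ with $w_m(s)<\varepsilon/4$. For infinitely many $N$, the first condition in (\ref{eq:good}) fails for at most $N/4$ of the indices $n\leqslant N$.

Next, by (\ref{eq:cf}) and (\ref{eq:Levy}), for all large $N$ we have
$$
\sum_{n=1}^N\log\frac1{q_n\delta_{n+m}}
\leqslant\sum_{n=1}^N\log\frac{2q_{n+m+1}}{q_n}
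\leqslant N\log2+(m+1)\log q_{N+m+1}\leqslant3(m+1)N .
$$
The terms on the left are positive. So, with $c=e^{-12(m+1)}$, the second condition in (\ref{eq:good}) fails for at most $N/4$ of the indices $n\leqslant N$. Thus, for infinitely many $N$, both conditions hold for at least $N/2$ indices.\qed

%---------------------------------------------------------------
\section{Proof of Theorems 1 and 2}\label{sec:proofs}

\subsection{Proof of theorem \ref{thm:family}}

Let $s\in I^*$ satisfy the conclusions of proposition \ref{prop:typical}, and those of proposition \ref{prop:isolated} for each of the countably many tracks which carry the breaks. This excludes only a null set.

Since $G'>0$ almost everywhere, the function $h=G^{-1}$ is absolutely continuous, by Zarecki's criterion \cite[chapter IX]{Natanson}. The density of $\mu$ is $h'$, and
$$
\int_0^1h'(x)^2\,dx=\int_{\T} h'\,d\mu=\int_0^1\frac{d\theta}{G'(\theta)}<\infty .
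$$
This proves statement $i)$.

Suppose now that some orbit has total jump $J\neq0$. This orbit contains a break $b(s)$, where $b$ is one of our tracks. Put $\varepsilon=|J|/4$, and choose $P\geqslant1$ such that
$$
\sum_{|k|\geqslant P}|\sigma(b_k)|\leqslant\varepsilon .
$$
Let $m$ and $c$ be given by proposition \ref{prop:isolated}, and let $n$ satisfy (\ref{eq:good}), with $q_n\geqslant4P$.

For $P\leqslant l\leqslant q_n-P$, the jump of $S_{q_n}$ at the point $b_{-l}$ is
$$
\sum_{k=-l}^{q_n-1-l}\sigma(b_k).
$$
This sum includes all the terms with $|k|<P$, so its absolute value is at least $3\varepsilon$. Hence one of the two one-sided limits of $S_{q_n}$ at $b_{-l}$ has absolute value at least $3\varepsilon/2$.

All the indices in the sum satisfy $|k|<q_n$. So the variation of $S_{q_n}$ on the interior of either interval $\Delta^\pm_{n+m}(b_{-l})$ is at most $W_{n,m}(s)\leqslant\varepsilon$. It follows that $|S_{q_n}|\geqslant\varepsilon/2$ throughout the interior of one of these two intervals.

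The same sign serves for at least half of the values of $l$. The corresponding intervals are floors of one tower, and each of them has $\mu$-measure $\delta_{n+m}$. Therefore
$$
\mu\{|S_{q_n}|\geqslant\varepsilon/2\}\geqslant\tfrac12(q_n-2P)\,\delta_{n+m}\geqslant c/4
$$
for infinitely many $n$. This contradicts proposition \ref{prop:typical}~$iii)$, and statement $ii)$ is proved.\qed

\subsection{Proof of theorem \ref{thm:main}}

We first record an elementary criterion.

\begin{lemma}\label{lem:MS}
Let $f$ be piecewise-affine, with rotation number $p/q$. If $f$ has a non-periodic point and no periodic break, then it is Morse--Smale.
\end{lemma}

\proof The periodic points form the non-empty closed set $\mathrm{Fix}(f^q)$, and $f^q$ is affine near each of them. Those with multiplier different from $1$ are isolated in this set, while those with multiplier $1$ are interior to it. The latter therefore form an open and closed proper subset of $\T$, which must be empty. By compactness, $\mathrm{Fix}(f^q)$ is finite.\qed

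The family $F_s=F+s$ is admissible on every compact interval. Let $b$ and $b'$ be breaks of $f$, possibly equal. For $k\geqslant1$ and $p\in\Z$, the equation
$$
F_s^k(b)=b'+p
$$
has at most one solution, since its left-hand side is strictly increasing in $s$. So, outside a countable set of parameters, no break is periodic and no two breaks lie on one orbit.

For such a parameter, the total jump along the orbit of a break $b$ is $\sigma(b)\neq0$. By theorem \ref{thm:family}~$ii)$, the rotation number is rational for almost every $s$. The last assertion of theorem \ref{thm:main} follows from lemma \ref{lem:MS}.\qed

%---------------------------------------------------------------
\section{Proof of Theorem 3}\label{sec:geometry}

\subsection{Dilation tori}

Only countably many directions contain a segment joining a vertex to a vertex, since each finite sequence of crossed sides accounts for finitely many of them. We call the other directions \textit{regular}.

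Let $\vartheta_0$ be a direction without closed leaves. Closing up a recurrent leaf in the standard way, we obtain a simple closed polygonal curve $\Gamma$, which avoids the vertices and is transverse to the foliation. The foliation has no topological singularities, so the complement of $\Gamma$ is an annulus. By the Poincar\'e--Bendixson theorem, every leaf crosses this annulus from one side to the other. By compactness, the same holds for all $\vartheta$ in a closed interval $I$ centred at $\vartheta_0$, and the crossing arcs have bounded length.

We parametrise $\Gamma$ by $\T$, in a piecewise-affine manner, and we count the subdivision points among its corners. The return maps $f_\vartheta$ are piecewise-affine, and they depend continuously on $\vartheta$. Their slopes are bounded above and away from zero.

A crossing arc which avoids the vertices develops onto a plane segment. The length of this segment, the ratio of the scales at its two ends, and the sines of the angles at which it meets $\Gamma$ all lie between positive constants. Hence, if one end is held fixed and $\vartheta$ increases, then the other end moves in a fixed sense, at a speed lying between two positive constants. For a suitable orientation of $\Gamma$, this gives (F2).

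A break of $f_\vartheta$ is either a corner of $\Gamma$, or the initial point of an arc which meets a vertex or ends at a corner. By the same estimate, these finitely many points are Lipschitz functions of $\vartheta$. So (F3) holds with $\nu=0$, and the family is admissible.

Let $\vartheta\in I^*$ be regular, and consider the leaf through a singular vertex $v$. Its passage through $v$ contributes a jump $\pm\log c(v)$, and it meets no other vertex. A passage through a corner of $\Gamma$ contributes two opposite jumps, on arrival and on departure. The total jump is thus non-zero, and theorem \ref{thm:family} shows that $I^*$ is a null set. Countably many intervals $I$ cover the directions without closed leaves. Therefore almost every direction has a closed leaf.

Finally, take a regular direction with a closed leaf. Cutting along this leaf and applying the Poincar\'e--Bendixson theorem, we see that the union of the closed leaves is compact, and that every other leaf spirals towards a closed leaf at each end. Closed leaves avoid the vertices, so their return maps are locally affine. As in lemma \ref{lem:MS}, the union of the non-hyperbolic ones is open and closed. It contains no vertex, and hence it is empty. The remaining closed leaves are isolated, so they are finite in number. This proves statement $i)$.\qed

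\subsection{Internal waves in a polygon}

We parametrise $\partial\Omega$ anticlockwise by normalised arc-length, and we discard the finitely many $\kappa$ for which some side has slope $\pm\kappa$. The involutions $\gamma^\pm$ are then piecewise-affine and orientation-reversing.

As $\kappa$ increases, the point $\gamma^+(x)$ moves anticlockwise and $\gamma^-(x)$ moves clockwise. On compact intervals of parameters, their speeds are comparable to the lengths of the respective chords. Since both maps reverse orientation, all the factors of an alternating product $w$ of $\gamma^+$ and $\gamma^-$ displace $w(x)$ in the same sense. This has two consequences.

First, consider a relation $w(v)=v'$ between vertices, in which at least one chord has positive length. It can hold only at isolated values of $\kappa$. We call $\kappa$ \textit{regular} if no such relation holds; this excludes a countable set. Second, $f_\kappa(x)$ moves anticlockwise, at a speed bounded below by a constant times the distance from $x$ to $f_\kappa(x)$.

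If $f_\kappa(x)=x$, then $\gamma^+(x)=\gamma^-(x)$. Both chords are then degenerate, and $x$ is a vertex. So if $f_\kappa$ has a fixed point, then every orbit converges to a vertex.

The remaining values of $\kappa$ form an open set. On each compact interval within it the family is admissible, with $\nu=0$ and with tracks $v$, $\gamma^-(v)$ and $\gamma^-\gamma^+(v)$, where $v$ runs over the vertices. For regular $\kappa$ in this set, no vertex is periodic. Since $\gamma^\pm$ conjugate $f_\kappa$ to its inverse, no break is periodic either.

It remains to compute the total jumps. Let $(\xi,\zeta)$ be the unit tangent vector to $\partial\Omega$, and define the step functions
$$
\chi=\log|\zeta+\kappa\xi|,\qquad
\beta=\log\Bigl|\frac{\zeta-\kappa\xi}{\zeta+\kappa\xi}\Bigr|.
$$
The involution $\gamma^\pm$ preserves the measure with density $|\zeta\mp\kappa\xi|$. Hence, away from finitely many points,
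$$
\varphi_\kappa=\beta\circ\gamma^--\beta\circ f_\kappa+\chi-\chi\circ f_\kappa .
$$
Let $\iota(x)$ be the jump of $\beta$ at $x$, which vanishes unless $x$ is a vertex. Along a non-periodic orbit $O$ the jumps of the last two terms cancel, and the total jump is
$$
J=-\sum_{x\in\gamma^-(O)}\iota(x)-\sum_{x\in O}\iota(x).
$$
If $\kappa$ is regular and $O$ is the orbit of a vertex $v$, then $O\cup\gamma^-(O)$ contains no other vertex. So $J$ equals $-\iota(v)$ or $-2\iota(v)$.

Let $(\xi,\zeta)$ and $(\xi',\zeta')$ be the tangents to the two sides at $v$, and put
$$
X=\zeta\zeta'-\kappa^2\xi\xi',\qquad Y=\kappa(\zeta\xi'-\xi\zeta').
$$
Then $\iota(v)=0$ if and only if $|X+Y|=|X-Y|$, that is, $XY=0$. The two sides are not parallel, so $Y\neq0$. The equation $X=0$ has at most one solution $\kappa>0$, unless one side is horizontal and the other is vertical. By the assumption on $\Omega$, there is a vertex at which this exception does not occur.

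For all but countably many of the remaining $\kappa$, the orbit of this vertex has non-zero total jump. By theorem \ref{thm:family}, the rotation number is rational for almost all of them, and lemma \ref{lem:MS} shows that $f_\kappa$ is then Morse--Smale. This proves statement $ii)$.\qed

%---------------------------------------------------------------
\begin{thebibliography}{99}

\bibitem{Arnold} V. I. Arnold, Small denominators I. Mappings of the circumference onto itself, \textit{Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 25} (1961).

\bibitem{BFG} A. Boulanger, C. Fougeron and S. Ghazouani, Cascades in the dynamics of affine interval exchange maps, \textit{Ergodic Theory Dynam. Systems} {\bf 40} (2020).

\bibitem{BGT} A. Boulanger, S. Ghazouani and G. Tahar, Closed geodesics in dilation surfaces, arXiv preprint (2021).

\bibitem{Boyd} C. Boyd, On the structure of the family of Cherry fields on the torus, \textit{Ergodic Theory Dynam. Systems} {\bf 5} (1985).

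\bibitem{DWZ} S. Dyatlov, J. Wang and M. Zworski, Mathematics of internal waves in a two-dimensional aquarium, \textit{Anal. PDE} {\bf 18} (2025).

\bibitem{DzhalilovKhanin} A. A. Dzhalilov and K. M. Khanin, On an invariant measure for homeomorphisms of a circle with a point of break, \textit{Funct. Anal. Appl.} {\bf 32} (1998).

\bibitem{Ghazouani} S. Ghazouani, Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms, \textit{Comm. Math. Phys.} {\bf 383} (2021).

\bibitem{Invitation} S. Ghazouani, Une invitation aux surfaces de dilatation, arXiv preprint (2019).

\bibitem{Herman77} M. R. Herman, Mesure de Lebesgue et nombre de rotation, in \textit{Geometry and Topology}, Lecture Notes in Math. {\bf 597}, Springer (1977).

\bibitem{Herman79} M. R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \textit{Publ. Math. IH\'ES} {\bf 49} (1979).

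\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, \textit{Ann. of Math.} {\bf 124} (1986).

\bibitem{KhaninVul} K. M. Khanin and E. B. Vul, Circle homeomorphisms with weak discontinuities, \textit{Adv. Soviet Math.} {\bf 3} (1991).

\bibitem{Khinchin} A. Ya. Khinchin, \textit{Continued Fractions}, University of Chicago Press (1964).

\bibitem{Khmelev} D. V. Khmelev, Rational rotation numbers for homeomorphisms with several break-type singularities, \textit{Ergodic Theory Dynam. Systems} {\bf 25} (2005).

\bibitem{LBC} M. Lenci, C. Bonanno and G. Cristadoro, Internal-wave billiards in trapezoids and similar tables, \textit{Nonlinearity} {\bf 36} (2023).

\bibitem{Liousse} I. Liousse, Nombre de rotation, mesures invariantes et ratio set des hom\'eomorphismes affines par morceaux du cercle, \textit{Ann. Inst. Fourier} {\bf 55} (2005).

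\bibitem{LV} J. H. Lowenstein and F. Vivaldi, Renormalization of a one-parameter family of piecewise isometries, arXiv:1406.6910 (2014).

\bibitem{MaasLam} L. R. M. Maas and F.-P. A. Lam, Geometric focusing of internal waves, \textit{J. Fluid Mech.} {\bf 300} (1995).

\bibitem{Matsumoto} S. Matsumoto, Derivatives of rotation number of one parameter families of circle diffeomorphisms, \textit{Kodai Math. J.} {\bf 35} (2012).

\bibitem{Natanson} I. P. Natanson, \textit{Theory of Functions of a Real Variable}, vol.~I, Ungar (1955).

\bibitem{NogueiraTroubetzkoy} A. Nogueira and S. Troubetzkoy, Chess billiards, \textit{Math. Intelligencer} {\bf 44} (2022).

\bibitem{Swiatek} G. \'Swi\c{a}tek, Rational rotation numbers for maps of the circle, \textit{Comm. Math. Phys.} {\bf 119} (1988).

\bibitem{Teplinsky} A. Teplinsky, A circle diffeomorphism with breaks that is absolutely continuously linearizable, \textit{Ergodic Theory Dynam. Systems} {\bf 38} (2018).

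\bibitem{Tsujii} M. Tsujii, Rotation number and one-parameter families of circle diffeomorphisms, \textit{Ergodic Theory Dynam. Systems} {\bf 12} (1992).

\end{thebibliography}
\end{document}
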